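\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Bt}{\widetilde{\mathcal B}}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\lam}{\lambda}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Spectral gap for hyperbolic weights]{Equilibrium states of endomorphisms of $\P^k$:\\ spectral gap for all hyperbolic weights}
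\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be any holomorphic endomorphism of $\P^k$ of degree $d\geq2$ and $\phi$ a H\"older weight on its small Julia set. We show that if the ergodic equilibrium states of $\phi$ have positive Lyapunov exponents, then the equilibrium state is unique and the transfer operator has a spectral gap on a Banach space containing the H\"older functions. For H\"older weights, this removes both the genericity assumption on $f$ and the bound on the oscillation of $\phi$ from a theorem of Bianchi and Dinh. For generic maps the space consists of continuous functions, and for small $\Cc^\gamma$ weights we reach every rate above $d^{-\gamma/2}$, which is optimal.

The main step is to prove that positivity of the exponents is equivalent to a pressure gap for the orbits issued from hypersurfaces. This extends to all dimensions a theorem of Inoquio-Renteria and Rivera-Letelier.
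\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\noindent{\bf Notation.}
Distances, balls $B(x,r)$ and Jacobians on $\P^k$ refer to the Fubini--Study form $\omega$. The closed $\eta$-neighbourhood of a set $A$ is $A^{(\eta)}$. For $0<\gamma\leq1$, $\Cc^\gamma$ is the space of $\gamma$-H\"older functions (Lipschitz if $\gamma=1$). The letter $C$ stands for constants which may change from line to line.

We fix a Lipschitz constant $L\geq2$ of the endomorphism $f$. Preimages are counted with multiplicity. We set
\[
S_n\phi:=\sum_{j<n}\phi\circ f^j,\qquad \dist_n(x,x'):=\max_{0\leq j\leq n}\dist(f^jx,f^jx'),
\]
and $B_n(x,\delta)$ is the closed $\delta$-ball for $\dist_n$. For $A\subset\P^k$, we let $\Sigma_n(A,\delta)$ be the supremum of $\sum_{x\in F}e^{S_n\phi(x)}$ over the sets $F\subset A$ which are $(n,\delta)$-separated, i.e., whose mutual $\dist_n$-distances exceed $\delta$. Finally, $Y_{n,\eta}$ is the set of points $x$ with $f^jx\in Y^{(\eta)}$ for $0\leq j\leq n$.

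\section{Introduction and results}

Let $f$ be a holomorphic endomorphism of $\P^k$ of algebraic degree $d\geq2$. Let $\mu$ be its measure of maximal entropy and $J:=\supp\mu$ its small Julia set. Throughout, $Y$ is either $J$ or $\P^k$, and the \emph{weight} $\phi$ is a real function in $\Cc^\gamma(Y)$, extended to a $\Cc^\gamma$ function on $\P^k$. For an invariant probability measure $\nu$ with entropy $h(\nu)$, put $P(\nu):=h(\nu)+\langle\nu,\phi\rangle$. The \emph{pressure} $P=P_Y(\phi)$ is the maximum of $P(\nu)$ over the measures carried by $Y$, and the maximizing measures are the \emph{equilibrium states}. We set $\lam:=e^P$ and consider the transfer operator
\[
\Ll g(y)=\Ll_\phi g(y):=\sum_{x\in f^{-1}(y)}e^{\phi(x)}g(x).
\]

Bianchi and Dinh \cite[Theorem 1.2]{BD2}, building on \cite{BD1}, proved that $\Ll$ has a spectral gap on a space of continuous functions on $\P^k$ containing $\Cc^\gamma$. They make two assumptions. The first is $\max\phi-\min\phi<\log d$. The second is the following genericity condition on the local degrees, with $Y=\P^k$:

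\medskip\noindent
{\bf (A)}\qquad $\displaystyle\lim_{n\to\infty}\frac1n\log\max_{a\in Y}\deg(f^n,a)=0$.

\medskip\noindent
For small weights they obtain every contraction rate $\beta>d^{-\gamma/(2\gamma+2)}$.

Earlier, Urba\'nski--Zdunik \cite{UZ} and Szostakiewicz--Urba\'nski--Zdunik \cite{SUZ} had obtained uniqueness, exponential mixing and limit theorems on $J$ for weights of oscillation less than a constant $\kappa_f$. This constant is $\log d$ when $J$ meets no periodic subvariety of the critical set. As far as we know, no spectral gap was available for $k\geq2$ and general $f$, nor for weights of large oscillation outside special classes of maps.

In dimension one the right class of weights is known. The theory of \cite{Pr,DU,Ha} applies when $P>\max_\nu\langle\nu,\phi\rangle$. Inoquio-Renteria and Rivera-Letelier \cite{IR} showed that this inequality holds exactly when all equilibrium states have a positive Lyapunov exponent. See \cite{LR} for a spectral gap for interval maps under the same inequality. Our goal is to reach this generality in every dimension.

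An ergodic measure $\nu$ is \emph{expanding} if $\log|\Jac f|\in L^1(\nu)$ and all its Lyapunov exponents are positive. Consider the condition

\medskip\noindent
{\bf (E)}\qquad every ergodic equilibrium state on $Y$ is expanding and supported by $J$.

\medskip\noindent
We call $\phi$ \emph{hyperbolic} if {\bf (E)} holds for $Y=J$, in which case the requirement on the support is void. Define the \emph{pressure of hypersurfaces} by
\[
Q=Q_Y(\phi):=\inf_{\eta>0}\ \sup_{\delta>0,\,D\geq1}\ \limsup_{n\to\infty}\frac1n\log\sup_{\deg Z\leq D}\Sigma_n(Z\cap Y_{n,\eta},\delta),
\]
where $Z$ runs over the algebraic hypersurfaces. Like $P$, it does not depend on the extension of $\phi$, and it is $1$-Lipschitz in $\phi$ for the sup norm. When $k=1$ it equals $\max_\nu\langle\nu,\phi\rangle$.

\begin{theorem}\label{t:char}
Let $f$ be any endomorphism of $\P^k$ of degree $d\geq 2$. A H\"older weight $\phi$ is hyperbolic if and only if $Q_J(\phi)<P_J(\phi)$.
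\end{theorem}

In particular, hyperbolicity is an open condition. The following is the main result.

\begin{theorem}\label{t:main}
Let $f$ be any endomorphism of $\P^k$ of degree $d\geq2$, let $Y=J$, and let $\phi\in\Cc^\gamma$ be hyperbolic. Fix $\theta$ with $e^{-\gamma(P-Q)/2}<\theta<1$. Then there are a probability measure $m_\phi$ with support $J$ and $\Ll^*m_\phi=\lam m_\phi$, and a Banach space $\Bc$ with continuous inclusions $\Cc^\gamma(J)\subset\Bc\subset L^1(m_\phi)$, such that:
\begin{enumerate}
\item[(i)] $\|\psi g\|_\Bc\leq C\|\psi\|_{\Cc^\gamma}\|g\|_\Bc$ for all $\psi\in\Cc^\gamma$ and $g\in\Bc$;
\item[(ii)] $\lam^{-1}\Ll$ is bounded on $\Bc$, with essential spectral radius at most $\theta$;
\item[(iii)] there are a non-negative $\rho\in\Bc$ and $\beta<1$ such that, for all $g\in\Bc$ and $n\geq0$,
\begin{equation}\label{e:gap}
\big\|\lam^{-n}\Ll^ng-\langle m_\phi,g\rangle\rho\big\|_\Bc\leq C\beta^n\|g\|_\Bc;
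\end{equation}
\item[(iv)] $\mu_\phi:=\rho m_\phi$ is the unique equilibrium state.
\end{enumerate}
\end{theorem}

Under {\bf (A)} the convergence is uniform.

\begin{theorem}\label{t:unif}
Assume that {\bf (A)} and {\bf (E)} hold on $Y$. Then $Q<P$, and (i)--(iv) hold on $Y$ for a Banach algebra $\Bc$ with $\Cc^\gamma(Y)\subset\Bc\subset\Cc^0(Y)$. We have $\rho>0$ and $1/\rho\in\Bc$. When $Y=\P^k$, we also have:
\begin{enumerate}
\item[(v)] $|g(y)-g(y')|\leq C_q\|g\|_\Bc(1+|\log\dist(y,y')|)^{-q}$ for every $q>0$;
\item[(vi)] for every $\beta>d^{-\gamma/2}$ there is a Banach space $\Bc_0$ with $\Cc^\gamma\subset\Bc_0\subset\Cc^0$, on which (i) and \eqref{e:gap} hold with this $\beta$ for all weights of small enough $\Cc^\gamma$ norm.
\end{enumerate}
\end{theorem}

We will see in Lemma \ref{l:crit} that {\bf (E)} holds as soon as
\begin{equation}\label{e:crit}
P>(k-1)\log d+\max_\nu\langle\nu,\phi\rangle,
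\end{equation}
where $\nu$ runs over the invariant probability measures on $Y$. As $P\geq k\log d+\min\phi$, this covers all H\"older weights of oscillation less than $\log d$. If all ergodic measures on $J$ are expanding, every H\"older weight is hyperbolic.

The threshold $d^{-\gamma/2}$ is optimal (Remark \ref{r:lattes}). For $k=1$, hyperbolicity is also necessary for the conclusion of Theorem \ref{t:unif} on $J$ (Remark \ref{r:dim1}). For $k\geq2$ we do not know whether the existence of a spectral gap forces hyperbolicity. Let us also point out that \cite{BD2} covers some weights and observables which are not H\"older, gives constants uniform in $\phi$, and proves a local limit theorem. We do not treat these points.

\begin{theorem}\label{t:stat}
Let $f$ and $\phi$ be as in Theorem \ref{t:main}, and let $\psi$ be a real H\"older function with $\langle\mu_\phi,\psi\rangle=0$. Then $t\mapsto P_J(\phi+t\psi)$ is analytic near $0$. There is $\beta<1$ such that $|\langle\mu_\phi,\psi\,(g\circ f^n)\rangle|\leq C\beta^n\|g\|_\infty$ for every bounded Borel function $g$. If $\psi$ is not a coboundary in $L^2(\mu_\phi)$, it satisfies the central limit theorem with error $O(n^{-1/2})$, the almost sure invariance principle with error $o(n^q)$ for every $q>1/4$, and the large deviation principle for deviations of small size.
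\end{theorem}

The main difficulty is to deduce $Q<P$ from {\bf (E)}. Positive exponents give no control on how often orbits of nearly maximal pressure come very close to the critical set, and for large weights the global bound $d^{(k-1)n}$ on volumes is of no use. We show that orbits which look typical for an expanding measure escape from any hypersurface at an exponential rate \emph{independent of its degree}. This independence allows us to propagate the gain along all orbits with Yomdin's theory.

Once $Q<P$ is known, most inverse branches avoid the critical values and a fine net of hyperplanes, and so they contract. Our norm measures oscillations along these branches. When {\bf (A)} fails, large multiplicities are absorbed by a weight built from the Jacobians along backward orbits.

Several tools come from earlier work. Comparing the entropy of a map with that of submanifolds of lower dimension is the idea behind Buzzi's entropy-expanding maps \cite{Bu2}. Yomdin's theory is used to control the loss of Lyapunov exponents in the study of strong positive recurrence \cite{BCS}, and recently in \cite{DL} for smooth maps with critical points and large topological entropy. Non-concentration results are proved in \cite{DFSU} for conformal systems and in \cite{BH} for measures on $\P^k$ of entropy larger than $(k-1)\log d$. We also use nice sets \cite{RL,Pi}, Przytycki's shrinking neighbourhoods \cite{Pr2}, and a weighted form of the count of inverse branches in \cite{BrD2}.

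\medskip\noindent{\bf Outline of the paper.}
Section \ref{s:prelim} contains preliminaries. In Section \ref{s:hyp} we prove that {\bf (E)} implies $Q<P$. In Section \ref{s:norm} we prove the converse and construct the norm. Theorems \ref{t:main} and \ref{t:unif} are proved in Section \ref{s:gap}, and Theorem \ref{t:stat} in Section \ref{s:stat}. \emph{From Section \ref{ss:mult} on, the case $Y=\P^k$ is only considered under {\bf (A)}.}

\section{Preliminaries}\label{s:prelim}

\subsection{Pressure and Yomdin's theorem}
Since $f$ is smooth, the entropy is upper semicontinuous \cite{Bu1}. So the equilibrium states form a non-empty compact set, and almost all their ergodic components are equilibrium states. Put $e_n(x):=\frac1n\sum_{j<n}\delta_{f^jx}$.

\begin{lemma}\label{l:LD}
For every closed set $\mathcal K$ of probability measures on $\P^k$ and every $\delta>0$,
\[
\limsup_{n\to\infty}\frac1n\log\Sigma_n(\{x:e_n(x)\in\mathcal K\},\delta)\leq\max\{P(\nu):\nu\in\mathcal K\text{ invariant}\}.
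\]
\end{lemma}
\begin{proof}
Misiurewicz's proof of the variational principle \cite[Theorem 9.10]{Wa} gives an invariant measure $\nu$ such that $P(\nu)$ is at least the left-hand side. This measure is a limit of convex combinations of measures $e_n(x)\in\mathcal K$, which settles the case where $\mathcal K$ is convex. In general, cover $\mathcal K$ by finitely many small closed convex sets and use the upper semicontinuity.
\end{proof}

By the upper semicontinuity again, for every $\eps>0$ there is $\eta>0$ such that, for all $\delta>0$ and $n$,
\begin{equation}\label{e:Yeta}
\Sigma_n(Y_{n,\eta},\delta)\leq C_\delta\, e^{\eps n}\lam^n.
\end{equation}

Set $l:=2k-2$. An \emph{$r$-chart} is a $\Cc^r$ map $\sigma\colon[0,1]^l\to\P^k$ whose derivatives of orders $1,\dots,r$ are bounded by $1$, and whose image lies in some algebraic hypersurface. Derivatives are computed through a fixed embedding of $\P^k$ in a Euclidean space. We will use the following form of the results of Yomdin and Gromov \cite{Yo,Gr}; see also \cite{Bu1,Bur}.

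\begin{theorem}\label{t:yomdin}
{\rm (i)} A hypersurface of degree at most $D$ is the union of the images of at most $C(D,r)$ $r$-charts.

{\rm (ii)} For every $\eps>0$ and every large enough $r$, there are $\delta,C>0$ with the following property. For each $r$-chart $\sigma$, each $x\in\P^k$ and each $N\geq1$, the set $\sigma^{-1}(B_N(x,\delta))$ is covered by the images of at most $Ce^{\eps N}$ maps $\psi\colon[0,1]^l\to[0,1]^l$ such that $\psi$ and all $f^j\circ\sigma\circ\psi$, $j\leq N$, are $1$-Lipschitz, and $f^N\circ\sigma\circ\psi$ is an $r$-chart.
\end{theorem}

\subsection{Expanding measures}
We refer to \cite{DS1} for the next facts. The exceptional set $\Ec$ is the largest totally invariant proper analytic subset of $\P^k$. The preimages of any point outside $\Ec$ equidistribute towards $\mu$, and repelling cycles are dense in $J$. An open set $O$ meeting $J$ therefore contains a smaller one which meets $J$ and is contained in its image by some iterate. It follows that any compact set disjoint from $\Ec$ lies in $f^n(O)$ for all large $n$.

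Call \emph{bump} a non-negative Lipschitz function which is positive at some point of $J$ and whose support is disjoint from $\Ec$. By the above,
\begin{equation}\label{e:bump}
\text{if $\chi$ is a bump and $K\subset\P^k\setminus\Ec$ is compact, then $\min_K\Ll^n\chi>0$ for all large $n$.}
\end{equation}
A component of $\Ec$ of dimension $j$ is totally invariant by some iterate $f^n$, which then has multiplicity $d^{n(k-j)}$ along it. Hence expanding measures do not charge $\Ec$, and {\bf (A)} implies $\Ec\cap Y=\emptyset$.

Let $(\hat f,\hat\nu)$ denote the natural extension of $(f,\nu)$, acting on orbits $\hat x=(x_n)_{n\in\mathbb Z}$. The following is classical \cite{BrD1,BDM,BeD}.

\begin{lemma}\label{l:pesin}
Let $\nu$ be ergodic and expanding. For $\hat\nu$-almost every $\hat x$ there is $j\geq1$ such that, for all $n$, the inverse branch of $f^n$ sending $x_0$ to $x_{-n}$ is defined on $B(x_0,1/j)$ and is $je^{-n/j}$-Lipschitz.
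\end{lemma}

\begin{lemma}\label{l:lower}
If $\nu$ is ergodic, expanding and supported by $J$, then $\limsup\frac1n\log\Ll^n\1(y)\geq P(\nu)$ for every $y\notin\Ec$.
\end{lemma}
\begin{proof}
Choose a set $\Lambda$ with $\hat\nu(\Lambda)>0$ on which $j$ is constant and $x_0$ lies in a fixed ball $B$, centred on $J$ and of diameter less than $1/j$. Fix $\eps>0$. By the theorems of Brin--Katok \cite{BK} and Birkhoff, for $\delta$ small and $n$ large, the set $\{x_{-n}:\hat x\in\Lambda\}$ contains an $(n,\delta)$-separated set $F$ with $\sum_Fe^{S_n\phi}\geq e^{n(P(\nu)-\eps)}$. Each point of $F$ lies in $h(B)$ for a branch $h$ given by Lemma \ref{l:pesin}. Each $h(B)$ contains a bounded number of points of $F$, and $S_n\phi$ has bounded oscillation on it. So $\Ll^n\1\geq C^{-1}e^{n(P(\nu)-\eps)}$ on $B$. It remains to recall that $B$ contains an iterated preimage of $y$.
\end{proof}

\subsection{Control of the multiplicities}\label{ss:mult}

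\begin{lemma}\label{l:count}
There is a dense set $X\subset Y\setminus\Ec$ with $f^{-1}(X)\subset X$ and with the following property. For every $\eps>0$ there are $V\colon X\to[1,\infty)$ and $\delta,C>0$ such that
\[
\sum_{x\in f^{-n}(y)\cap B_n(a,3\delta)}V(x)\leq Ce^{\eps n}V(y)\qquad\text{for all }y\in X,\ a\in\P^k,\ n\geq0.
\]
Under {\bf (A)} we can take $X=Y$ and $V=\1$.
\end{lemma}
\begin{proof}
Under {\bf (A)}, choose $N$ with $\deg(f^N,\cdot)\leq e^{\eps N}$ on $Y$. By compactness, a small ball meeting $Y$ contains at most $e^{\eps N}$ points of any fibre of $f^N$. We conclude by iteration.

Let now $Y=J$ and let $f$ be arbitrary. For a large constant $b$, set
\[
W(y):=\sup_{n\geq0}\ \max_{x\in f^{-n}(y)}e^{-bn}|\Jac f^n(x)|^{-1}\in[1,\infty],\qquad X:=J\cap\{W<\infty\}.
\]
Then $X\cap\Ec=\emptyset$. If $f(x)\in X$, then $x$ is not critical and
\[
W(x)\leq e^b\,|\Jac f(x)|\,W(f(x)).
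\]
So $f^{-1}(X)\subset X$. Take $V:=W^s$, with $s>0$ so small that $(e^b\max|\Jac f|)^s\leq e^\eps$. Choose $\xi>0$ with $d^k(e^b\xi)^s\leq1$. On a small enough ball, either $f$ is injective or $|\Jac f|\leq\xi$. In both cases, the sum of $V$ over the points of $f^{-1}(y)$ in this ball is at most $e^\eps V(y)$. The estimate follows by iteration.

To get the density of $X$, we show that $\mu(X)=1$. Put $\omega_j:=d^{-j}(f^j)^*\omega$. Recall that $\mu$ is the $k$-th power of the Green current, and that this current equals $\omega_j+dd^cg_j$ with $\|g_j\|_\infty\leq Cd^{-j}$. Let $t:=e^{1-bn}$ and $v:=\log^+(t/|\Jac f^n|)$. The function $\log|\Jac f^n|$ is p.s.h.\ modulo $(k+1)(f^n)^*\omega$. So $dd^cv$ is a difference of positive closed currents of mass $O(d^n)$, and an integration by parts gives $|\langle\mu-\omega_{n+j}^k,v\rangle|\leq Cd^{-j}$. Moreover,
\[
\langle\omega_{n+j}^k,v\rangle\leq C^j\int v\,|\Jac f^n|^2\omega^k\leq C^jt^2.
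\]
Taking $j=(k+1)n$ and $b$ large, we get
\[
\mu\{|\Jac f^n|\leq e^{-bn}\}\leq\langle\mu,v\rangle\leq Cd^{-(k+1)n}.
\]
The image of this set by $f^n$ has measure at most $Cd^{-n}$, because $f^*\mu=d^k\mu$. Since $\mu$ does not charge the postcritical set, the Borel--Cantelli lemma gives $\mu(X)=1$.
\end{proof}

We can decrease $\delta$ so that $\phi$ varies by at most $\eps$ between points at distance at most $3\delta$. If $F$ is a maximal $(n,\delta)$-separated subset of a set $A$, every point at $\dist_n$-distance at most $2\delta$ from a point of $A$ lies in some $B_n(a,3\delta)$ with $a\in F$. Hence, for $y\in X$,
\begin{equation}\label{e:count}
\sum_{x\in f^{-n}(y)\cap A}e^{S_n\phi(x)}V(x)\leq Ce^{2\eps n}\,\Sigma_n(A,\delta)\,V(y).
\end{equation}
As $X$ does not depend on $\eps$, we deduce from \eqref{e:Yeta} that
\begin{equation}\label{e:upper}
\limsup_{n\to\infty}\tfrac1n\log\Ll^n\1(y)\leq P\qquad\text{for all }y\in X.
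\end{equation}

\subsection{An auxiliary conformal measure}
The next lemma is a variant of the Patterson--Sullivan construction.

\begin{lemma}\label{l:conf}
There are $0<\lam_0\leq\lam$ and a Radon measure $m_0$ on $\P^k\setminus\Ec$ such that $\Ll^*m_0=\lam_0m_0$ and $m_0$ charges every open set meeting $J$.
\end{lemma}
\begin{proof}
The operator $\Ll$ preserves the continuous functions with compact support in $\P^k\setminus\Ec$. Fix a bump $\chi$. For $t\geq\lam$, let $\mathcal K_t$ be the convex set of Radon measures $m\geq0$ with $\langle m,\chi\rangle=1$ and $\Ll^*m\leq tm$. By \eqref{e:bump}, $\mathcal K_t$ is vaguely compact and its elements charge every bump. For $t>\lam$ and $y\in X$, it contains a multiple of $\sum t^{-n}(\Ll^*)^n\delta_y$, by \eqref{e:upper}. So $\mathcal K_\lam=\bigcap_{t>\lam}\mathcal K_t$ is not empty. The continuous map $m\mapsto\Ll^*m/\langle m,\Ll\chi\rangle$ preserves $\mathcal K_\lam$, and the Schauder--Tychonoff theorem gives $m_0$.
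\end{proof}

\section{The pressure of hypersurfaces}\label{s:hyp}

In this section we prove the following result.

\begin{theorem}\label{t:QP}
If {\bf (E)} holds on $Y$, then $Q<P$.
\end{theorem}

\subsection{Escape from hypersurfaces}
The essential point of the next statement is that $c$ does not depend on $D$.

\begin{proposition}\label{p:NC}
Let $\nu$ be an invariant probability measure, almost all of whose ergodic components are expanding and supported by $J$. There are $\vartheta,c>0$ and open sets $G_N$ with the following property. Given $\delta>0$ and $D\geq1$, for all large $N$ we have $\nu(G_N)>\vartheta$ and
\[
\Sigma_N\big(G_N\cap Z^{(L^{-2N})},\delta\big)\leq e^{-cN}\lam^N
\]
for every hypersurface $Z$ of degree at most $D$.
\end{proposition}

\begin{proof}
{\bf Step 1: a nested family of branches.}
By Lemma \ref{l:pesin}, we can find affine coordinates centred at a point of $J$, with balls $\B_R:=\{|z|<R\}$, and a set $\Lambda$ with $\hat\nu(\Lambda)>0$, such that the following holds. The ball $\overline\B_9$ is very small in $\P^k$ and disjoint from $\Ec$. For $\hat x\in\Lambda$ we have $x_0\in\B_1$, and the inverse branches along $\hat x$ are defined on $\B_9$ and contract exponentially, uniformly in $\hat x$. Choose $n_1$ so that the branch of $f^{jn_1}$ is $100^{-j}$-Lipschitz for all $j$.

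Let $\Sc$ be the set of inverse branches $h$ of $f^{jn_1}$ on $\B_9$, $j\geq0$, such that $f^{(j-i)n_1}\circ h$ is $100^{-i}$-Lipschitz for $0\leq i\leq j$. We call $|h|:=jn_1$ the \emph{order} of $h$. If $j\geq1$ and $h(\B_9)$ meets $\B_2$, then $h(\B_9)$ has diameter at most $4^{-j}$ in our coordinates, and so it lies in $\B_3$. The set $\Sc$ is stable under $h\mapsto f^{in_1}\circ h$ for $i\leq j$, and under composition when it is defined.

Let $U_j$ be the connected component containing $\B_1$ of the union of the sets $h(\B_1)$ with $h\in\Sc$ and $|h|\leq jn_1$. We check by induction that $U_j\subset\B_2$. A point of $U_j\setminus\B_1$ belongs to a connected union $O$ of sets $h(\B_1)$ with $0<|h|\leq jn_1$, such that $O$ meets $\B_1$. Take $h$ of minimal order in this union. Then $f^{|h|}(O)\subset U_{j-1}\subset\B_2$. Since $h(\B_2)$ is a component of $f^{-|h|}(\B_2)$, we get $O\subset h(\B_2)$. Thus $\diam O\leq1/4$ and $O\subset\B_2$.

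Set $U:=\bigcup U_j$, so that $\B_1\subset U\subset\B_2$. If $h\in\Sc$ and $h(U)$ meets $U$, then $U\cup h(U)$ is a connected union of sets $h'(\B_1)$ with $h'\in\Sc$, and so $h(U)\subset U$. Call such an $h$ a \emph{node}. If $h,h'$ are nodes with $|h|\leq|h'|$ and $h(U)\cap h'(U)\neq\emptyset$, then $h'':=f^{|h|}\circ h'$ is a node and $h'=h\circ h''$. So the sets $h(U)$ are nested or disjoint. The \emph{nodes of $x\in U$} are the nodes $h_0=\mathrm{id},h_1,h_2,\dots$ such that $x\in h_i(U)$, listed by increasing order.

Since $\phi$ is H\"older, Lemma \ref{l:conf} gives, uniformly in the node $h$, the Borel set $A\subset\B_9$ and the point $x\in h(\B_9)$,
\begin{equation}\label{e:dist}
m_0(h(A))\asymp\lam_0^{-|h|}e^{S_{|h|}\phi(x)}m_0(A).
\end{equation}

If $\hat x$ and $\hat f^n\hat x$ are in $\Lambda$ and $n_1$ divides $n$, then $x_0$ has a node of order $n$. By Birkhoff's theorem, there is $\vartheta>0$ such that these integers $n$ have a density larger than $2\vartheta$ for a set of $\hat x\in\Lambda$ of measure larger than $2\vartheta$. Put $q:=\lfloor\vartheta N\rfloor$ and let $\eps>0$ be a constant to be fixed in Step 4. Let $G_N$ be the open set of points of $U$ having at least $q+1$ nodes of order at most $N$, and a node of order in $[N,(1+\eps)N]$. Then $\nu(G_N)>\vartheta$ for large $N$.

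\smallskip\noindent{\bf Step 2: doubling indices.}
Write $Z=\{R=0\}$ in our coordinates, with $R$ a polynomial of degree at most $D$. For the nodes $h_i$ of a point $x$, set
\[
u_i:=\log|R\circ h_i|,\qquad a_i:=\sup_{\B_9}u_i-\sup_{\B_3}u_i.
\]
Bernstein's inequality gives $a_0\leq2D$. If $Z$ meets $h_i(\B_{5/2})$, the Schwarz lemma on the balls of radii $11/2$ and $13/2$ around a zero of $R\circ h_i$ gives $a_i\geq1/10$.

The p.s.h.\ functions $u$ on $\B_9$ with $\sup_{\B_9}u=0$ and $\sup_{\B_3}u\geq-1$ form a bounded set in $L^1_{\rm loc}$. By the Chern--Levine--Nirenberg inequality, they are bounded in $L^1(\mu|_{\B_{1/2}})$, and $\mu(\B_{1/2})>0$. So we can choose a point $b_i\in J\cap\B_{1/2}$, depending only on the node $h_i$, with
\[
u_i(b_i)\geq\sup_{\B_9}u_i-C_0a_i,
\]
where $C_0$ is independent of $Z$ and $h_i$. Given $0<s<1/10$, we say that $i$ is a \emph{hit} for $x$ if $|h_i^{-1}(x)-b_i|<2s$. We claim that, for $i\leq i'$ and $\Delta:=|h_{i'}|-|h_i|$,
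\begin{align}
a_i+\dots+a_{i'}&\leq C_1a_i(1+\Delta),\label{e:drop1}\\
a_i+\dots+a_{i'}&\leq C_1a_i\big(1+\Delta/|\log s|\big)\quad\text{if $i$ is a hit},\label{e:drop2}
\end{align}
with $C_1$ independent of $Z$ and $s$.

Indeed, $h_{j+1}(\B_9)\subset h_j(\B_3)$ for every $j$, so the left-hand side is at most $\sup_{\B_9}u_i-\sup_{\B_3}u_{i'}$. Put $z:=h_i^{-1}(x)\in\B_2$ and $M(t):=\sup_{|w-z|<t}u_i(w)-\sup_{\B_9}u_i$ for $t\leq 7$. As $f$ is $L$-Lipschitz, $h_i^{-1}\circ h_{i'}(\B_3)$ contains the ball of centre $z$ and radius $t_\Delta:=L^{-\Delta}/2$. The left-hand side is thus at most $-M(t_\Delta)$. The function $M$ is non-positive, increasing and convex in $\log t$. Hence
\[
-M(t)\leq-M(t_0)\max\Big(1,\frac{\log(7/t)}{\log(7/t_0)}\Big)\qquad\text{for }t,t_0<7.
\]
We always have $-M(5)\leq a_i$, and $-M(2s)\leq C_0a_i$ for a hit. The claim follows.

\smallskip\noindent{\bf Step 3: a measure estimate.}
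Let $A$ be the set of $x\in U$ having nodes $h_0,\dots,h_q$ of order at most $N$ such that $a_i\geq1/10$ for all $i\leq q$. We show that
\begin{equation}\label{e:mA}
m_0(A)\leq e^{-2cN}\quad\text{for large }N,
\end{equation}
with $c>0$ independent of $D$ and $\eps$.

For $x\in A$, cut $\{0,\dots,q\}$ into consecutive intervals. A new interval starts as soon as $a_i$ is less than half of its value at the start of the current one. There are at most $p:=1+\log_2(20D)$ intervals. Say that $i$ is \emph{low} if $a_i$ is at most $K$ times the value at the start of its interval, where $K:=8C_1/\vartheta$. This property depends only on the node $h_i$.

By \eqref{e:drop1}, at most $C_1(p+N)/K$ indices are not low. In an interval, every $a_j$ is at least $a_i/(2K)$ for any low index $i$ of this interval. So, by \eqref{e:drop2}, at most $2C_1K(p+N/|\log s|)$ indices come at or after the first low hit of their interval. Fix $s$ with $|\log s|\geq16C_1K/\vartheta$, and $n_2$ with $4^{-n_2}<s$. Let $I(x)$ be the set of indices $i\leq q-n_2$ such that no index $j\leq i$ in the interval of $i$ is a low hit. For large $N$, the set $I(x)$ contains at least $\vartheta N/2$ low indices, and none of them is a hit.

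The set $I(x)$ is a union of at most $p$ intervals, so it takes at most $(q+2)^{2p}$ values. Fix one value $I$ and a residue class modulo $n_2$, and let $I'$ be the part of $I$ in this class. Let $A'$ be the set of $x\in A$ with $I(x)=I$ for which $I'$ contains at least $n_3:=\lfloor\vartheta N/(2n_2)\rfloor$ low indices. The sets $A'$ cover $A$.

For $t\leq n_3$, let $E_t\supset A'$ be the union of the sets $h_i(U)$, where $x$ runs over $A'$ and $i$ is the $t$-th low index of $x$ in $I'$. Two such sets are equal or disjoint, since being the $t$-th low index in $I'$ depends only on the node. For $x\in A'$, the index $i$ is not a hit. As $h_i^{-1}\circ h_{i+n_2}(U)$ has diameter less than $s$, the set $h_{i+n_2}(U)$ avoids
\[
H_i:=h_i(\{|w-b_i|<s\})\subset h_i(U).
\]
Hence $E_{t+1}$ is contained in $E_t$ and avoids all these sets $H_i$. By \eqref{e:dist} and Lemma \ref{l:conf}, $m_0(H_i)\geq c_0m_0(h_i(U))$ for some $c_0=c_0(s)\in(0,1)$. Therefore $m_0(E_{t+1})\leq(1-c_0)m_0(E_t)$, and
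\[
m_0(A)\leq n_2(q+2)^{2p}(1-c_0)^{n_3-1}m_0(U).
\]
Only $p$ depends on $D$. This proves \eqref{e:mA}.

\smallskip\noindent{\bf Step 4: conclusion.}
Let $F\subset G_N\cap Z^{(L^{-2N})}$ be $(N,\delta)$-separated, and let $x\in F$. For $i\leq q$, the set $h_i(\B_{5/2})$ contains a ball of centre $x$ and radius $C^{-1}L^{-N}$, so it meets $Z$ when $N$ is large. Thus $x\in A$. Let $h$ be the first node of $x$ of order at least $N$. Then $h(U)\subset A$, and the sets $h(U)$ obtained in this way are equal or disjoint. Each of them contains at most $C(\delta)$ points of $F$, because the maps $f^j\circ h$, $j\leq N$, are uniformly Lipschitz. As $|h|\leq(1+\eps)N$ and $\lam_0\leq\lam$, \eqref{e:dist} gives
\[
e^{S_N\phi(x)}\leq Ce^{\eps(\|\phi\|_\infty+|P|)N}\lam^Nm_0(h(U)).
\]
We sum over $F$, use \eqref{e:mA}, and choose $\eps$ with $\eps(\|\phi\|_\infty+|P|)<c$.
\end{proof}

\subsection{Approximation of charts by hypersurfaces}
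The charts produced by Yomdin's theorem lie in hypersurfaces of uncontrolled degree. The next lemma replaces them by hypersurfaces of bounded degree.

\begin{lemma}\label{l:approx}
For every $r\geq2$ there is $D$ such that, for every $0<\zeta\leq1$, the image of any $r$-chart lies in the $D\zeta^{r/k}$-neighbourhood of a union of at most $D\zeta^{-l}$ hypersurfaces of degree at most $D$.
\end{lemma}
\begin{proof}
This is clear for $k=1$, so assume $l\geq k\geq2$. All constants may depend on $r$. Cut $[0,1]^l$ into $O(\zeta^{-l})$ cubes of side at most $\zeta$, each sent into a bounded part of an affine chart, and rescale each cube to $[0,1]^l$. We obtain maps $\sigma=p+O(\zeta^r)$ in the $\Cc^1$ norm, where $p\colon\C^l\to\C^k$ is polynomial of degree less than $r$, with bounded coefficients.

On a dense open set, $\sigma$ locally takes values in a complex submanifold of dimension less than $k$. So the $k\times k$ minors of the complex matrix $(\partial\sigma_i/\partial t_j)$ vanish identically. Those of $Dp$ are thus $O(\zeta^r)$ on $[0,1]^l$. Being polynomials of bounded degree, they are also $O(\zeta^r)$ on the polydisc $\Omega:=\{\max|t_j|<2\}$.

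There are finitely many $k$-dimensional affine subspaces $E_i\subset\C^l$, depending only on $k$ and $r$, such that $p([0,1]^l)\subset\bigcup p(E_i\cap\Omega)$. This is trivial if $l=k$. Otherwise, the fibre of $p$ through a point $t\in[0,1]^l$ contains a variety through $t$ of pure dimension $l-k$ and degree at most $r^k$. The effective cycles of $\P^l$ with this dimension and degree bound which meet $[0,1]^l$ form a compact family. Each of them has an isolated intersection in $\Omega$ with some $k$-dimensional affine subspace, and so do the nearby cycles. Finitely many subspaces therefore suffice.

We are reduced to a polynomial map $p\colon\C^k\to\C^k$ of degree less than $r$ and to the points $y=p(t)$ with $\max|t_i|\leq R$ and $|\Jac p(t)|\leq C\zeta^r$, for a fixed $R$. If $p$ is not dominant, its image lies in a hypersurface of bounded degree. Otherwise, $p$ is a finite unramified covering over the complement of a hypersurface $Z$ of bounded degree. Enlarge $Z$ so that it contains the images of the hyperplanes $\{t_i=R+1\}$ and $\{t_i=R+2\}$ for all $i$.

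If the ball of centre $y$ and radius $\xi$ avoids $Z$, then $p$ has an inverse branch $h$ on this ball with $h(y)=t$. Each coordinate of $h$ omits two values, so Landau's theorem gives $\|Dh(y)\|\leq C/\xi$. Hence $1\leq C\zeta^r\xi^{-k}$, that is, $\xi\leq C\zeta^{r/k}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:QP}}
Fix an equilibrium state $\nu$ and let $\vartheta,c,G_N$ be given by Proposition \ref{p:NC}. Apply Lemma \ref{l:approx} with $\zeta:=e^{-cN/8k}$ and with $r$ so large that $\zeta^{r/k}\leq L^{-3N}$. We obtain, for each $\delta>0$, all large $N$ and every $r$-chart $\sigma$,
\begin{equation}\label{e:goodblock}
\Sigma_N(G_N\cap\im\sigma,\delta)\leq e^{-cN/2}\lam^N.
\end{equation}
Set $\eps:=c\vartheta/20$. Increase $r$ and choose $\delta$ so that Theorem \ref{t:yomdin}(ii) applies and $\phi$ varies by at most $\eps$ between points at distance at most $\delta$. Using \eqref{e:Yeta}, choose $\eta$ and then a large $N$ such that $\nu(G_N)>\vartheta$, \eqref{e:goodblock} holds,
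\begin{equation}\label{e:badblock}
\Sigma_N(Y_{N,\eta},\delta)\leq e^{\eps N}\lam^N,
\end{equation}
and the number of maps in Theorem \ref{t:yomdin}(ii) is at most $\frac12e^{2\eps N}$. The set $\mathcal U_\nu$ of probability measures giving mass larger than $\vartheta$ to $G_N$ is an open neighbourhood of $\nu$. We claim that, for all $D$ and $\delta'>0$,
\begin{equation}\label{e:local}
\limsup_{n\to\infty}\frac1n\log\sup_{\deg Z\leq D}\Sigma_n\big(\{x\in Z\cap Y_{n,\eta}:e_n(x)\in\mathcal U_\nu\},\delta'\big)\leq P-\frac{c\vartheta}4.
\end{equation}

Let $x$ be in this set and put $q:=\lfloor n/N\rfloor-1$. There is $i<N$ such that $x_j:=f^{i+jN}(x)$ lies in $G_N$ for at least $\vartheta n/N-2$ indices $j<q$. Let $I$ be the set of these indices. Cover $Z$ by a bounded number of charts $\sigma$, so small that $f^t\circ\sigma$ is an $r$-chart for every $t\leq N$. Fix $i$, $I$ and a chart $\sigma$ whose image contains $x$, and put $\sigma_0:=f^i\circ\sigma$.

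We now follow the parameter of $x$ through a tree of charts. Given $\sigma_j$, with $x_j\in\im\sigma_j$, choose a point $a_j$ such that $x_j\in B_N(a_j,\delta)$. We take it in a fixed maximal $(N,\delta)$-separated subset of $G_N\cap\im\sigma_j$ if $j\in I$, and of $Y_{N,\eta}$ otherwise. Then choose a map $\psi_j$, given by Theorem \ref{t:yomdin}(ii) for $\sigma_j$ and $a_j$, whose image contains the current parameter of $x$. Set $\sigma_{j+1}:=f^N\circ\sigma_j\circ\psi_j$.

At a leaf of this tree, the maps $f^t\circ\sigma\circ\psi_0\circ\dots\circ\psi_{q-1}$, $t\leq n$, are Lipschitz with a constant independent of $n$. So a leaf accounts for at most $C(\delta')$ points of an $(n,\delta')$-separated set. Each of them satisfies
\[
e^{S_n\phi(x)}\leq C\prod_{j<q}e^{S_N\phi(a_j)+\eps N}.
\]
We sum over the tree, starting from the leaves, by means of \eqref{e:goodblock} and \eqref{e:badblock}. We then sum over $\sigma$, $i$, and the at most $2^q$ sets $I$. The total is at most $C(e^{4\eps N}\lam^N)^qe^{-c\vartheta n/2}$, which gives \eqref{e:local}.

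Finitely many of the sets $\mathcal U_\nu$ cover the compact set of equilibrium states. For small $\eta$, the upper semicontinuity of the entropy shows that $P(\nu')$ is bounded by a constant less than $P$ for all invariant measures $\nu'$ carried by $Y^{(\eta)}$ and lying outside these sets. Lemma \ref{l:LD} and \eqref{e:local} then give $Q<P$. \qed

\section{Inverse branches and construction of the norm}\label{s:norm}

\subsection{Branches on shrinking balls}\label{ss:branches}
Let $\delta>0$ be small. Given $N\geq0$ and $x\in\P^k$, put
\[
\varrho_N:=\delta L^{-N},\qquad D_n:=B\Big(x,\frac{n+2}{2n+2}\,\varrho_N\Big)\quad\text{for }n\geq N.
\]
We define \emph{branches of level $n$} by induction. The identity of $D_N$ is the only branch of level $N$. A branch $h\colon D_n\to\P^k$ of level $n$ is \emph{stopped} if $h(D_n)$ contains a critical value of $f$, or if one of its lifts $h'$, defined by $f\circ h'=h$, satisfies $\diam h'(D_{n+1})>2\delta$. Otherwise, the restrictions of its $d^k$ lifts to $D_{n+1}$ are branches of level $n+1$.

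By construction, for a branch of level $n$,
\begin{equation}\label{e:bowen}
\text{$h(D_n)$ has diameter at most $2\delta$ for $\dist_n$.}
\end{equation}
For $0<s\leq2\delta$, we say that $h$ is \emph{$s$-bad} if it is stopped or if $\diam h(D_{n+1})\geq s$.

\begin{lemma}\label{l:net}
There is a constant $D_0$ and, for all $n$ and $s$, a family $\Zc_n(s)$ of at most $C(n+2)^4s^{-2}$ hypersurfaces of degree at most $D_0$, independent of $N$ and $x$, such that the image of every $s$-bad branch of level $n$ meets one of them.
\end{lemma}
\begin{proof}
Let $h\colon D_n\to\P^k$ be holomorphic, with small image and $\diam h(D_{n+1})\geq s$. Write $h$ in a standard affine chart where its coordinates are bounded by $2$. Some coordinate has a directional derivative of size at least $s/(C\varrho_N)$ at a point of $D_{n+1}$. The radii of $D_n$ and $D_{n+1}$ differ by at least $\varrho_N(n+2)^{-2}/2$. By Bloch's theorem, the image of $D_n$ under this coordinate contains a disc of radius $s(n+2)^{-2}/C$. So $h(D_n)$ meets a hyperplane $\{z_i=wz_j\}$, where $w$ belongs to a fixed net of the disc $\{|w|\leq2\}$ with $O((n+2)^4s^{-2})$ points.

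Let $\Zc_n(s)$ consist of these hyperplanes, their images by $f$, and the set of critical values of $f$. For small $\delta$, a branch and its lifts have small images, and we apply the above to them.
\end{proof}

The next proposition and Theorem \ref{t:QP} prove Theorem \ref{t:char}.

\begin{proposition}\label{p:converse}
Every ergodic measure $\nu$ on $Y$ with $P(\nu)>Q$ is expanding.
\end{proposition}
\begin{proof}
Choose $\eps>0$ and $\tau<1$ with $\tau^{-2}<e^{P(\nu)-Q-3\eps}$. Apply the theorems of Brin--Katok and Birkhoff to $\hat f^{-1}$. For small $\delta$, we get a set $\Lambda$ with $\hat\nu(\Lambda)>0$ such that
\[
\nu(B_n(x_{-n},6\delta))\leq Ce^{S_n\phi(x_{-n})-n(P(\nu)-\eps)}\qquad\text{for }\hat x\in\Lambda,\ n\geq0.
\]
Let $\deg Z\leq D_0$. If $B_n(x_{-n},2\delta)$ meets $Z$, then $x_{-n}$ lies in $B_n(a,3\delta)$ for some $a$ in a maximal $(n,\delta)$-separated subset of $Z\cap Y_{n,2\delta}$. For small $\delta$, the set of $\hat x\in\Lambda$ for which this happens thus has measure at most $Ce^{-n(P(\nu)-Q-3\eps)}$.

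By the Borel--Cantelli lemma, for almost every $\hat x\in\Lambda$ there is $N$, with $\tau^N\leq2\delta$, such that $B_n(x_{-n},2\delta)$ meets no member of $\Zc_n(\tau^n)$ for $n\geq N$. Start the above construction at $x=x_{-N}$. By \eqref{e:bowen} and Lemma \ref{l:net}, the branch of level $n$ along $\hat x$ exists for all $n\geq N$ and is not $\tau^n$-bad. Cauchy's inequality gives $\|Df^{n-N}(x_{-n})^{-1}\|\leq C(\hat x)\tau^n$. By Birkhoff's theorem $\log|\Jac f|$ is integrable, and all the exponents are at least $|\log\tau|$.
\end{proof}

\begin{lemma}\label{l:crit}
We have $Q\leq(k-1)\log d+\max_\nu\langle\nu,\phi\rangle$, and \eqref{e:crit} implies {\bf (E)}.
\end{lemma}
\begin{proof}
We use Gromov's argument, see \cite[Section 1.7]{DS1}. If $\deg Z\leq D$, the graph $\{(x,\dots,f^nx):x\in Z\}$ has volume $O(n^{k-1}d^{(k-1)n})$. By Lelong's inequality, the $(n,\delta)$-separated subsets of $Z$ have cardinality $O(n^{k-1}d^{(k-1)n})$. Moreover, given $\eps>0$, we have $S_n\phi\leq n(\max_\nu\langle\nu,\phi\rangle+\eps)$ on $Y_{n,\eta}$ for small $\eta$ and large $n$. This proves the inequality.

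Under \eqref{e:crit}, the ergodic equilibrium states are expanding by Proposition \ref{p:converse}. Their entropy exceeds $(k-1)\log d$, so they are supported by $J$, by a theorem of de Th\'elin and Dinh; see again \cite[Section 1.7]{DS1}.
\end{proof}

\subsection{Matching the preimages of two points}
From now on we assume {\bf (E)}, so that $Q<P$. Set
\[
T:=\lam^{-1}\Ll,\qquad\theta_0:=e^{-\gamma(P-Q)/2}.
\]
Fix $\theta_0<\theta_1<\theta<1$ and put $\kappa:=\theta_1/\theta$. Choose $\eps>0$ with $e^{3\eps}\theta_0<\theta_1$, and increase $L$ so that $L^{-\gamma}\leq\theta_0$. Let $V$ be given by Lemma \ref{l:count}. Take $\delta$ so small that this lemma, \eqref{e:count} and Lemma \ref{l:net} apply, and that
\begin{equation}\label{e:Qbound}
\Sigma_n(Z\cap Y_{n,2\delta},\delta)\leq Ce^{n(Q+\eps)}\qquad\text{whenever }\deg Z\leq D_0.
\end{equation}
Consider the radii $t\leq1$ such that, for all $y\in\P^k$ and $j\leq N$, the components of $f^{-j}(B(y,t))$ have diameter at most $\varrho_N/4$. Let $t_N>0$ be half of their supremum.

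A triple $(N,y,y')$ is \emph{admissible} if $y,y'\in X$ and $\dist(y,y')<t_N$. To each admissible triple we attach a tree of pairs $(z,z')\in f^{-n}(y)\times f^{-n}(y')$. Its level $n$ is denoted by $\mathcal M_n$, and $\mathcal M_0:=\{(y,y')\}$.

For $n<N$, the two points of a pair $(z,z')\in\mathcal M_n$ lie in the same component $O$ of $f^{-n}(B(y,t_N))$. Every component of $f^{-1}(O)$ contains as many preimages of $z$ as of $z'$. We match them in any fixed way, by the identity if $z=z'$, and get $d^k$ children.

For each pair $(x,x')\in\mathcal M_N$, we then run the construction of Section \ref{ss:branches} at $x$. Note that $x'\in D_n$ for all $n\geq N$. The descendants of $(x,x')$ at level $n$ are the pairs $(h(x),h(x'))$, where $h$ is a branch of level $n$. Such a pair is called stopped or $s$-bad if $h$ is. Thus a stopped pair has no children, and the children of any other pair match all the preimages of $z$ with all those of $z'$.

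Give each pair $(z,z')\in\mathcal M_n$ the mass
\[
w(z,z'):=\lam^{-n}e^{S_n\phi(z)}\,\frac{V(z)+V(z')}{V(y)+V(y')}.
\]

\begin{lemma}\label{l:mass}
Uniformly in the admissible triple, we have, for $n\geq N$ and $0<s\leq2\delta$,
\begin{equation}\label{e:bad}
w(\{\text{$s$-bad pairs in }\mathcal M_n\})\leq C(n+2)^4e^{3\eps n}\min\big(1,s^{-2}e^{-n(P-Q)}\big),
\end{equation}
and, for all $n\geq0$,
\begin{equation}\label{e:key}
w(\{\text{stopped pairs in }\mathcal M_n\})+\sum_{\mathcal M_n}w(z,z')\dist(z,z')^\gamma\leq C\theta^n\kappa^N.
\end{equation}
\end{lemma}
\begin{proof}
Consider the pairs of $\mathcal M_n$ whose two points lie in $B_n(a,2\delta)$ for some point $a$ of a given set $A$. We apply Lemma \ref{l:count} to both $y$ and $y'$, as in the proof of \eqref{e:count}. This shows that these pairs have total mass at most $Ce^{2\eps n}\lam^{-n}\Sigma_n(A,\delta)$.

With $A=Y$ we get $w(\mathcal M_n)\leq Ce^{3\eps n}$. With $A=Z\cap Y_{n,2\delta}$ and $Z\in\Zc_n(s)$, we get \eqref{e:bad} from \eqref{e:bowen}, Lemma \ref{l:net} and \eqref{e:Qbound}.

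Let $n\geq N$. A pair with $\dist(z,z')\geq s$ is $s$-bad, and a stopped pair is $2\delta$-bad. Multiply \eqref{e:bad} by $s^\gamma$ and sum over $s=2^{1-j}\delta$, $j\geq0$. We find that the left-hand side of \eqref{e:key} is at most $C(n+2)^4e^{3\eps n}\theta_0^n\leq C\theta_1^n$.

For $n<N$, no pair is stopped and $\dist(z,z')^\gamma\leq\theta_0^N$. So the left-hand side is at most $C\theta_1^N$. In both cases we conclude with $\theta_1^{\max(n,N)}\leq\theta^n\kappa^N$.
\end{proof}

\subsection{The norm}
For $g\colon X\to\C$, define $\|g\|_V:=\sup|g|/V$ and
\[
|g|_*:=\sup_{(N,y,y')}\ \sup_{n\geq0}\ \frac{\lam^{-n}\sum_{\mathcal M_n}e^{S_n\phi(z)}|g(z)-g(z')|}{\theta^n\kappa^N\,(V(y)+V(y'))},
\]
where the first supremum is over the admissible triples. Let $\Bt$ be the Banach space of functions with finite norm $\|g\|:=|g|_*+\|g\|_V$. Composing a real function with a $1$-Lipschitz function does not increase $|\cdot|_*$.

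\begin{proposition}\label{p:LY}
For $g\in\Bt$ and $\psi\in\Cc^\gamma$ we have
\begin{gather}
|\psi g|_*\leq\|\psi\|_\infty|g|_*+C\|\psi\|_{\Cc^\gamma}\|g\|_V,\label{e:module}\\
|Tg|_*\leq\theta|g|_*+C\|g\|_V,\qquad\|Tg\|_V\leq C\|g\|_V.\label{e:LY}
\end{gather}
The unit ball of $\Bt$ is totally bounded for $\|\cdot\|_V$, and bounded functions are dense in $\Bt$ for $\|\cdot\|_V$. The essential spectral radius of $T$ is at most $\theta$. The same bound holds for $g\mapsto T(\chi g)$ if $\chi$ is Lipschitz and $0\leq\chi\leq1$.
\end{proposition}
\begin{proof}
Inequality \eqref{e:module} follows from \eqref{e:key}, and Lemma \ref{l:count} gives $TV\leq CV$. For a stopped pair we use
\[
|Tg(z)-Tg(z')|\leq C\|g\|_V(V(z)+V(z')).
\]
For any other pair, summing over its children $(x,x')$, we have
\[
|Tg(z)-Tg(z')|\leq\lam^{-1}\sum e^{\phi(x)}\Big(|g(x)-g(x')|+C\|g\|_V\dist(x,x')^\gamma V(x')\Big).
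\]
Multiply by $\lam^{-n}e^{S_n\phi(z)}$ and sum over $\mathcal M_n$. The terms $|g(x)-g(x')|$ contribute at most $\theta^{n+1}\kappa^N(V(y)+V(y'))|g|_*$. The others are bounded by \eqref{e:key} at the levels $n$ and $n+1$. This proves \eqref{e:LY}.

The term $n=0$ in the definition of $|g|_*$ gives
\begin{equation}\label{e:modulus}
|g(y)-g(y')|\leq\kappa^N|g|_*(V(y)+V(y'))\qquad\text{if }\dist(y,y')<t_N.
\end{equation}
Partition $X$ into finitely many sets $X_i$ of diameter less than $t_N$, and choose $y_i\in X_i$ with $V(y_i)\leq2\inf_{X_i}V$. The step function equal to $g(y_i)$ on $X_i$ is within $3\kappa^N|g|_*$ of $g$ for $\|\cdot\|_V$. Total boundedness follows. It also follows that the truncations $\max(-t,\min(g,t))$ of a real $g\in\Bt$ converge to $g$ for $\|\cdot\|_V$ as $t\to\infty$. Their norms are at most $\|g\|$.

By iteration, both operators $R$ in the statement satisfy
\begin{equation}\label{e:LYn}
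\|R^ng\|\leq\theta^n\|g\|+C_n\|g\|_V.
\end{equation}
By Hennion's theorem \cite{He}, this inequality and the total boundedness imply that the essential spectral radius of $R$ is at most $\theta$.
\end{proof}

\section{Spectral gap for the transfer operator}\label{s:gap}

\subsection{The peripheral spectrum}
Let $R$ be one of the operators in Proposition \ref{p:LY}. For some $\beta<1$ we have
\begin{equation}\label{e:expansion}
R^ng=\sum_{|z|\geq1}z^np_z(n)+O(\beta^n).
\end{equation}
The sum runs over finitely many eigenvalues, $p_z$ is a polynomial with coefficients in $\Bt$, and $p_z(0)=\Pi_zg$ is the spectral projection of $g$. We can evaluate \eqref{e:expansion} at the points of $X$. If $R^ng(y)$ grows subexponentially for every $y\in X$, then $p_z=0$ for $|z|>1$. If it is bounded for every $y$, the remaining $p_z$ are constant. If it tends to $0$ for every $y$, they all vanish.

Since $R$ is invertible on the range of $\Pi_z$, with spectrum $\{z\}$ there, \eqref{e:LYn} also gives
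\begin{equation}\label{e:weak}
\sup_j\|g_j\|<\infty\ \text{ and }\ \|g_j\|_V\to0\quad\Longrightarrow\quad\Pi_zg_j\to0.
\end{equation}
By truncation, each $\Pi_z$ is determined by its values on bounded functions. So \eqref{e:upper} shows that $T$ has no eigenvalue of modulus larger than $1$. By Lemma \ref{l:lower}, its spectral radius is $1$.

Let $\Pc$ be the span of the eigenvectors of $T$ with eigenvalues of modulus $1$. Choose $n_j\to\infty$ such that $z^{n_j}\to1$ for all these eigenvalues. For $g\in\Pc$, the sequence $T^ng$ is bounded and $T^{n_j}g\to g$.

\begin{lemma}\label{l:link}
Every non-zero $g\in\Pc$ with $g\geq0$ is bounded from below on $X$ by a bump.
\end{lemma}
\begin{proof}
{\bf Case $Y=J$.} Take $y\in X$ with $g(y)>0$. Choose $\tau<1$ with $\tau^{-3}e^{3\eps}<e^{P-Q}$, and let $N$ be large. For an admissible triple $(N,y,y')$ and $n\geq N$, let $\mathcal A_n\subset\mathcal M_n$ be the set of pairs such that, for $N\leq i\leq n$, their ancestor of level $i$ is not $\tau^i$-bad. The first components $z$ of these pairs do not depend on $y'$.

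By \eqref{e:bad}, the $\tau^i$-bad pairs of level $i$ have mass at most $C\tau^i$. We use this for $y'=y$, together with the bound $T^{n-i}g\leq CV$, and get
\[
\lam^{-n}\sum_{\mathcal A_n}e^{S_n\phi(z)}g(z)\geq T^ng(y)-C\tau^NV(y).
\]
On $\mathcal A_n$ we have $|S_n\phi(z)-S_n\phi(z')|\leq C$. Hence, by the definition of $|g|_*$,
\begin{align*}
T^ng(y')&\geq C^{-1}\lam^{-n}\sum_{\mathcal A_n}e^{S_n\phi(z)}g(z')\\
&\geq C^{-1}\Big(T^ng(y)-C\tau^NV(y)-\theta^n|g|_*\big(V(y)+V(y')\big)\Big).
\end{align*}
Fix $N$ with $C\tau^NV(y)\leq g(y)/2$ and let $n=n_j\to\infty$. We obtain $g\geq g(y)/(2C)$ on $X\cap B(y,t_N)$. This suffices, since $y\in J\setminus\Ec$.

\smallskip\noindent{\bf Case $Y=\P^k$.} Here $V=\1$, and $g$ is continuous by \eqref{e:modulus}. We must show that $g$ does not vanish identically on $J$. Assume that it does. After replacing $g$ by the Ces\`aro limit of $T^ng$, which is non-zero and vanishes on $J$, we have $Tg=g$. Fix $y$ with $g(y)>0$.

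Put $g_\eta:=\min(g,\eta)$. As $0\leq T^ng_\eta\leq g$, we have $T^ng_\eta=\sum z^n\Pi_zg_\eta+o(1)$. By \eqref{e:weak}, we can fix $\eta>0$ such that $T^ng_\eta(y)\leq g(y)/2$ for all large $n$.

Consider on $f^{-n}(y)$ the probability $\pi_n(x):=\lam^{-n}e^{S_n\phi(x)}g(x)/g(y)$. We have $f_*\pi_n=\pi_{n-1}$, and $\pi_n\{g\leq\eta\}\leq1/2$ for large $n$. So, for large $n$, with $\pi_n$-probability at least $1/4$, the measure $e_n(x)$ gives mass at least $1/4$ to the closed set $\{g\geq\eta\}$. This set is disjoint from $J$, so no equilibrium state charges it. By Lemma \ref{l:LD} and \eqref{e:count}, applied with an arbitrarily small $\eps$, the above probability tends to $0$. This is a contradiction.
\end{proof}

\begin{proposition}\label{p:simple}
There are $\rho\in\Bt$, positive on $X$, a positive functional $\ell$ on $\Bt$ and $\beta<1$ such that $\ell(\1)=1$ and $\|T^ng-\ell(g)\rho\|\leq C\beta^n\|g\|$. The functional $\ell$ is positive on bumps.
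\end{proposition}
\begin{proof}
Let $p+1$ be the maximal size of the Jordan blocks of $T$ on the unit circle, and set $S:=\lim n_j^{-p}T^{n_j}$. This is a non-zero positive operator which commutes with $T$ and has range in $\Pc$. If $p\geq1$, then $S^2=0$. If $p=0$, then $S$ is a projection onto $\Pc$. As $S$ is determined by its values on bounded functions, $S\1\neq0$.

No equilibrium state is carried by $\Ec$. So there is a Lipschitz function $0\leq\chi\leq1$, equal to $1$ near $\Ec\cap Y$, such that the invariant measures on $Y\cap\supp\chi$ satisfy $P(\nu)<P$. We take $\chi=0$ if $\Ec\cap Y=\emptyset$. We claim that
\begin{equation}\label{e:nonzero}
S(\1-\chi)\neq0.
\end{equation}
Otherwise, by positivity, $S(\chi g)=Sg$ for every bounded $g\in\Bt$. With $Rg:=T(\chi g)$, this gives $T^nS\1=SR^n\1$. By Lemma \ref{l:LD} and \eqref{e:count} with a small $\eps$, the sequence $R^n\1$ tends to $0$ pointwise on $X$, hence in $\Bt$ by \eqref{e:expansion}. This is impossible, since $S\1$ is a non-zero element of $\Pc$.

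By Lemma \ref{l:link} and \eqref{e:bump}, for every non-zero $g\in\Pc$ with $g\geq0$ and every large $n$, there is $c>0$ with
\begin{equation}\label{e:spread}
T^ng\geq c(\1-\chi).
\end{equation}
If $p\geq1$, taking $g=S\1$ gives $0=ST^nS\1\geq cS(\1-\chi)$, which contradicts \eqref{e:nonzero}. So $p=0$.

Let $g\in\Pc$ be real, and put $\rho_\pm:=Sg^\pm$. Then $\rho_+-\rho_-=g$ and $\min(\rho_+,\rho_-)=\rho_+-g^+$. Hence $S\min(\rho_+,\rho_-)=0$. Suppose that $\rho_+$ and $\rho_-$ are both non-zero. They satisfy \eqref{e:spread} with the same $n$ and $c$, and therefore
\[
\rho_\pm=\lim_jT^{n_j-n}T^n\rho_\pm\geq c\,\psi,\qquad\text{where }\psi:=\lim_jT^{n_j-n}(\1-\chi)\in\Pc.
\]
We have $\psi\geq0$ and $T^n\psi=S(\1-\chi)\neq0$. So $S\min(\rho_+,\rho_-)\geq c\psi\neq0$, a contradiction.

Thus every real element of $\Pc$ has constant sign. As $\Pc$ is stable under conjugation, it has dimension one. It is spanned by $\rho:=S\1\geq0$, and the corresponding eigenvalue is $1$. Write $Sg=\ell(g)\rho$. Then \eqref{e:expansion} gives the estimate. The positivity of $\rho$ follows from Lemma \ref{l:link} and \eqref{e:bump}. That of $\ell$ on bumps follows from \eqref{e:bump} and \eqref{e:nonzero}.
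\end{proof}

\subsection{Proof of Theorem \ref{t:main}}\label{ss:proofmain}
By \eqref{e:module}, $\Bt$ contains $\Cc^\gamma(Y)$. Let $\Bc_1\subset\Bt$ be the closure of the set of functions of finite norm which extend continuously to $Y$. It is invariant under $T$ and under multiplication by $\Cc^\gamma$ functions, and it contains $\rho=\lim T^n\1$.

Since $\ell$ is positive and $\ell(\1)=1$, it is given on the continuous elements of $\Bt$ by a probability measure $m_\phi$ on $Y$. We have $\Ll^*m_\phi=\lam m_\phi$, and $m_\phi$ charges every open set meeting $J$. For a continuous $g\in\Bt$ we have
\[
\langle m_\phi,|g|\rangle=\ell(|g|)\leq C\|g\|.
\]
So we get a bounded map $\iota\colon\Bc_1\to L^1(m_\phi)$. It commutes with $T$ and with multiplication by $\Cc^\gamma$ functions.

Let $\Bc$ be the image of $\iota$ with the quotient norm, and keep the notation $\rho$ for $\iota(\rho)$. Assertions (i) and (iii) follow from \eqref{e:module} and Proposition \ref{p:simple}. The part of the resolvent set of $T$ in $\{|z|>\theta\}$ is connected. So the spectral projections $\Pi_z$ with $|z|>\theta$ preserve $\Bc_1$ and $\ker\iota$, and (ii) follows from Proposition \ref{p:LY}.

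We now prove (iv). Let $\psi\in\Cc^\gamma$ be real. By \eqref{e:module}, the operators $\Ll_{\phi+t\psi}=\Ll(e^{t\psi}\,\cdot)$ on $\Bt$ depend analytically on $t$. For small $t$ they have a simple dominant eigenvalue $\lam(t)$, which is analytic and satisfies
\[
\lam'(0)/\lam=\ell(\psi\rho)=\langle\rho m_\phi,\psi\rangle.
\]
Fix $y\in X$. For small real $t$, the sequence $\lam(t)^{-n}\Ll^n_{\phi+t\psi}\1(y)$ has a limit close to $\rho(y)>0$. By Theorem \ref{t:char}, the weight $\phi+t\psi$ is hyperbolic. So Lemma \ref{l:lower} and \eqref{e:upper} give
\begin{equation}\label{e:pressure}
P_J(\phi+t\psi)=\log\lam(t).
\end{equation}
Any equilibrium state $\nu$ of $\phi$ satisfies $P_J(\phi+t\psi)\geq P+t\langle\nu,\psi\rangle$, with equality at $t=0$. Hence $\langle\nu,\psi\rangle=\langle\rho m_\phi,\psi\rangle$ for every $\psi$, that is, $\nu=\rho m_\phi$. \qed

\subsection{Proof of Theorem \ref{t:unif}}
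We have $X=Y$ and $V=\1$, and we take $\Bc:=\Bt$. By \eqref{e:modulus}, its elements are continuous. Clearly $|gg'|_*\leq\|g\|_\infty|g'|_*+\|g'\|_\infty|g|_*$, so $\Bc$ is a Banach algebra. The function $\rho$ is continuous and positive, and so $1/\rho\in\Bc$.

Assertions (i)--(iii) follow from Propositions \ref{p:LY} and \ref{p:simple}. Evaluating \eqref{e:gap} at a point of $J$ shows that $m_\phi$ is supported by $J$. By {\bf (E)}, the equilibrium states on $Y$ are those on $J$, and (iv) follows from Section \ref{ss:proofmain}.

Let $Y=\P^k$. By \cite[Corollary 4.4]{DS2}, see the proof of \cite[Lemma 3.1]{BD2}, {\bf (A)} has the following consequence. For every $a>1$ there is $C$ such that, for large $N$, the set $f^{-N}(B(y,t))$ lies within distance $Ct^{1/a^N}$ of $f^{-N}(y)$. Its components then have diameter at most $2Cd^{kN}t^{1/a^N}$. Thus $\log(1/t_N)=O(Na^N)$ for every $a>1$, and (v) follows from \eqref{e:modulus}.

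To prove (vi), we may assume $\beta<1$. Consider the weight $0$. By Lemma \ref{l:crit}, it satisfies {\bf (E)} and $P-Q\geq\log d$. We can thus construct its space $\Bt$ with $d^{-\gamma/2}<\theta<\beta$. Let $\Bc_0$ be the closed span in $\Bt$ of the functions $T^n\psi$ with $n\geq0$ and $\psi\in\Cc^\gamma$. It is invariant under $T$, and also under multiplication by $\Cc^\gamma$ functions because $\psi'\,T^n\psi=T^n(\psi\cdot\psi'\circ f^n)$.

Under {\bf (A)}, we have $\|T^n\psi-\langle\mu,\psi\rangle\|_\infty\leq C_a a^{-n}\|\psi\|_{\Cc^2}$ for every $1<a<d$, by \cite[Corollary 1.2]{DS2}. By interpolation, this norm is $O(\theta^n)$ for $\psi\in\Cc^\gamma$. Hence the projections $\Pi_z$ with $|z|>\theta$ and $z\neq1$ vanish on $\Cc^\gamma$, and therefore on $\Bc_0$. Apart from the simple eigenvalue $1$, the spectrum of $T$ on $\Bc_0$ thus lies in $\{|z|\leq\theta\}$.

When $\|\phi\|_{\Cc^\gamma}$ is small, $\Ll_\phi=\Ll_0(e^\phi\,\cdot)$ is a small perturbation of $\Ll_0$ on $\Bc_0$. It has a simple dominant eigenvalue, and the rest of its spectrum is smaller in modulus by a factor less than $\beta$. The weight $\phi$ satisfies \eqref{e:crit}. So the uniform convergence proved above identifies this eigenvalue with $e^{P}$, and the associated projection with $\langle m_\phi,\cdot\rangle\rho$. \qed

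\subsection{Optimality}

\begin{remark}\label{r:lattes}
Let $f$ be a Latt\`es map. So $f\circ\Theta=\Theta\circ A$, where $\Theta$ is a ramified covering from a complex torus and $A$ is affine, with linear part $\sqrt d$ times a unitary map. The local degrees of the $f^n$ are bounded, so {\bf (A)} holds. Take $\phi=0$, and a smooth bump $\chi$ supported away from the critical values of $\Theta$. On $\supp\chi$ we have $\|Df^n\|\leq Cd^{n/2}$. So, for smooth $g$,
\[
\|\chi\,(g\circ f^n)\|_{\Cc^\gamma}\leq Cd^{\gamma n/2},\qquad T^n\big(\chi\,(g\circ f^n)\big)=g\,T^n\chi\to\langle\mu,\chi\rangle g.
\]
Suppose that $T$ had essential spectral radius less than $d^{-\gamma/2}$ on a Banach space with continuous inclusions $\Cc^\gamma\subset\Bc\subset L^1(\mu)$. Then all smooth functions $g$ would lie in a fixed finite-dimensional space, which is absurd. So neither the exponent $\gamma/2$ in Theorem \ref{t:main} nor the threshold in (vi) can be improved.
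\end{remark}

\begin{remark}\label{r:dim1}
Let $k=1$ and $Y=J$. Then {\bf (A)} always holds, as $J$ contains no periodic critical point. Suppose that $\Ll\rho=\lam\rho$ for a positive continuous function $\rho$, and let $\nu$ be an ergodic equilibrium state. Since $\lam\,\rho\circ f>e^\phi\rho$, we get
\[
h(\nu)=P-\langle\nu,\phi\rangle=\Big\langle\nu,\log\frac{\lam\,\rho\circ f}{e^\phi\rho}\Big\rangle>0.
\]
By Ruelle's inequality, $\nu$ is expanding. Thus the conclusion of Theorem \ref{t:unif} holds on $J$ if and only if $\phi$ is hyperbolic.
\end{remark}

\section{Statistical properties of equilibrium states}\label{s:stat}

We prove Theorem \ref{t:stat}. After decreasing $\gamma$, we can assume that $\psi\in\Cc^\gamma$. The analyticity of the pressure follows from \eqref{e:pressure}. For bounded $g$ we have
\[
\langle\mu_\phi,\psi\,(g\circ f^n)\rangle=\langle m_\phi,g\,T^n(\psi\rho)\rangle,
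\]
and $T^n(\psi\rho)=O(\beta^n)$ in $L^1(m_\phi)$ by \eqref{e:gap}. This gives the decay of correlations. In particular, the variance
\[
\sigma^2:=\langle\mu_\phi,\psi^2\rangle+2\sum_{n\geq1}\langle\mu_\phi,\psi\,(\psi\circ f^n)\rangle
\]
is finite and $\|S_n\psi\|^2_{L^2(\mu_\phi)}=n\sigma^2+O(1)$. If $\sigma=0$, the sums $S_n\psi$ are bounded in $L^2(\mu_\phi)$, and so $\psi$ is a coboundary.

Assume that $\sigma>0$. The operators $T_t:=T(e^{t\psi}\,\cdot)$ form an entire family on $\Bc$, and
\[
\big\langle\mu_\phi,e^{\sum_{j<n}t_j\psi\circ f^j}\big\rangle=\langle m_\phi,T_{t_{n-1}}\cdots T_{t_0}\rho\rangle\qquad\text{for all }t_0,\dots,t_{n-1}\in\C.
\]
By \eqref{e:gap}, for small $t$ the operator $T_t$ has a simple dominant eigenvalue $\alpha(t)$, analytic in $t$. Differentiating the last identity twice, with all $t_j$ equal, gives $\alpha(t)=\exp(\sigma^2t^2/2+o(t^2))$.

These are the hypotheses of the spectral criteria for the Berry--Esseen theorem and the almost sure invariance principle \cite[Theorems 3.7 and 5.2]{Go}, and of the local G\"artner--Ellis theorem. All three are stated in this form in \cite[Appendix A]{BD2}, and they give the remaining assertions. \qed

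\end{document}
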